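# Points of bounded height on the fibres of a rational map from a toric variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a weak form of the Batyrev–Manin upper bound for the typical fibre of an arbitrary rational map from a smooth projective split toric variety. On projective space, if the conjecture predicts a saving of $B^{\Delta}$ over the trivial bound, we save $B^{\sqrt{2\Delta}/3}$. No condition is imposed on the degree, the dimension or the singularities. The proof compares the values of the map along rational curves modulo powers of several primes. The exponent is then interpreted by means of foliations.

**Contents.** 1. Introduction. 2. Preliminaries. 3. First step. 4. Second step. 5. Conclusion and interpretation of the exponent.

## 1. Introduction

Let $V$ be a smooth projective split toric variety over $\mathbf Q$, and let $\pi:V\dashrightarrow Z$ be a dominant rational map to a variety of positive dimension. We are interested in the number of points of bounded height on the fibres of $\pi$. In this introduction we take $V=\mathbf P^n$, which has $\asymp B^{n+1}$ rational points of height at most $B$.

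Let $\widetilde X$ be a desingularization of the closure of a component of the geometric generic fibre, and let $H$ be the hyperplane class. Put
$$a=\inf\{t\geqslant 0 : K_{\widetilde X}+tH \text{ is pseudo-effective}\},\qquad \Delta=n+1-a .$$
The conjecture of Batyrev and Manin [BM] predicts $O(B^{n+1-\Delta+\varepsilon})$ points on a dense open subset of a general fibre. We shall show (Theorem 5.4) that there is an $\eta>0$ such that *all but $O(B^{n+1-\eta})$ points of height at most $B$ lie on a fibre containing at most*
$$B^{\,n+1-\frac13\sqrt{2\Delta}}$$
*such points.* For a pencil of hypersurfaces of degree $d$ with a smooth member, one has $\Delta=\min(d,n+1)$. The result thus covers the Fano, Calabi–Yau and general type ranges alike.

It also gives an inverse theorem (Corollary 5.6). If $\pi$ takes at most $B^s$ values on the points of height at most $B$, then its fibres are swept out by rationally connected subvarieties of codimension at most $9s^2/2$ in $\mathbf P^n$. This bound depends neither on $n$ nor on the degree of $\pi$.

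For an individual hypersurface, the circle method gives an asymptotic formula when the dimension is exponentially large in the degree. This is due to Birch [Bi] in projective space and to Mignot [M1, M2] in a class of toric varieties; see also Pieropan and Schindler [PS]. Diao and Wurzinger [DW] recently lowered Birch's threshold to $2^{d+1}-3$ variables. Hase-Liu [HL] obtained a quadratic threshold over suitable function fields.

Outside the range of the circle method, the savings known over $\mathbf Q$ are small. Dimension growth [Sa2] saves $B^{2-\varepsilon}$, and van der Corput differencing saves about $B^4$ [Ma]. The determinant method [HB] covers the points by $B^{n/d^{1/(n-1)}+\varepsilon}$ divisors, and this exponent is about $n-\log d$. When $d$ and $n$ are comparable, the exponent saved by these results is at most logarithmic. Ours is of order $\sqrt d$.

The theorem falls short of the conjecture in two respects. It gives a square root of the expected saving, and it concerns the fibre through a typical point. It says nothing about a fibre prescribed in advance.

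Section 2 fixes the setting and defines a slope invariant $\delta$ of $\pi$. In Section 3 we show that the restrictions of $\pi$ to rational curves of large degree $r$ depend on at least $\delta r-O(1)$ parameters. Section 4 is the core of the paper. There we consider curves lying in one residue class modulo a large integer $M$. The values of $\pi$ along such a curve are strongly constrained modulo powers of $M$, but remain independent modulo a power of a new prime. The new residue therefore cannot be predicted from the old ones, and this can be repeated about $\sqrt{2\delta}$ times. In Section 5 we prove that $\delta\geqslant\Delta$ and conclude.

The argument of Section 4 is an arithmetic version of the reconstruction argument of Ta-Shma, Zuckerman and Safra [TZS] for Reed–Muller extractors. It is combined with the $p$-adic Taylor expansion familiar from Postnikov's work on character sums. The passage from families of curves to the invariant $a$, through the Grauert–Mülich argument and foliations, follows ideas of Lehmann, Riedl and Tanimoto [LRT].

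## 2. Preliminaries

### 2.1. Toric varieties and heights

Let $n=\dim V$, and let $D_1,\dots,D_N$ be the toric divisors. The universal torsor of $V$ is an open subset of $\mathbf A^N$. Each rational point of the open torus has a primitive integral lift $x\in\mathbf Z^N$, and the numbers $|x_i|$ do not depend on the lift [Sa1]. We shall use the Euler sequence
$$0\to\mathcal O_V^{\,N-n}\to\bigoplus_{i=1}^N\mathcal O_V(D_i)\to T_V\to0. \tag{1}$$

Fix a curve class $\beta$ such that the numbers $\beta_i=D_i\cdot\beta$ are positive integers. Write
$$|\beta|=\sum_i\beta_i=-K_V\cdot\beta,\qquad \beta_-=\min_i\beta_i,\qquad \beta_+=\max_i\beta_i .$$
In the spirit of [Pe], we bound all the heights at once. Let $\mathcal B(B)$ be the set of rational points of the open torus at which $\pi$ is defined and whose primitive lift satisfies $|x_i|\leqslant B^{\beta_i}$ for all $i$.

Then $\#\mathcal B(B)\ll B^{|\beta|}$, and a proper closed subset of $V$ contains $O(B^{|\beta|-\beta_-})$ of these points. If $L$ is ample, their $L$-height is $O(B^{L\cdot\beta})$. When $V=\mathbf P^n$ and $\beta$ is the class of a line, $\mathcal B(B)$ is the set of points of height at most $B$ in a dense open subset.

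For $r\geqslant1$ put
$$S_r=\bigoplus_{i=1}^N H^0(\mathbf P^1,\mathcal O(r\beta_i)).$$
We also regard $S_r$ as the space of tuples of polynomials in $t$ of degrees at most $r\beta_i$. A general $\gamma\in S_r$ defines a morphism $\gamma:\mathbf P^1\to V$ of class $r\beta$ [Co].

For each $t$, evaluation at $t$ is a surjective linear map on $S_r$. Hence the map
$$\mathrm{ev}:(\gamma,t)\longmapsto(\gamma(t),t)\in V\times\mathbf P^1$$
is smooth, and its non-empty fibres are irreducible. It follows that $\beta$ is movable, and that a general $\gamma$ avoids any given closed subset of codimension at least $2$.

### 2.2. The invariant $\delta$

Sheaves are considered over $\mathbf C$, and we write $\deg\mathcal G=c_1(\mathcal G)\cdot\beta$. Let $\mathcal K\subset T_V$ be the saturated subsheaf which generically equals $\ker d\pi$.

Let $\mathcal F\subset\mathcal K$ be the step of the Harder–Narasimhan filtration with respect to $\beta$ that collects the positive slopes; see [GKP] for such filtrations. The sheaf $\mathcal F$ may be zero. Every subsheaf $\mathcal G\subset\mathcal K$ satisfies $\deg\mathcal G\leqslant\deg\mathcal F$. We define
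$$\delta=|\beta|-\deg\mathcal F=\deg(T_V/\mathcal F).$$
By (1), the restriction of $T_V/\mathcal F$ to a general $\gamma$ is a non-zero quotient of an ample bundle. So $\delta>0$.

### 2.3. Two $p$-adic lemmas

For a vector, $|\cdot|_p$ denotes the supremum norm.

**Lemma 2.1.** *Let $f\in\mathbf Z[X_1,\dots,X_k]$ be non-zero and let $p$ be a prime. There is a $c>0$ with the following property. Let $I_1,\dots,I_k$ be sets of at least $T\geqslant1$ consecutive integers, and let $u_1,\dots,u_k$ be integers prime to $p$. Then the proportion of $x\in I_1\times\dots\times I_k$ with $|f(u_1x_1,\dots,u_kx_k)|_p<1/T$ is $O_{f,p}(T^{-c})$.*

*Proof.* We first check, by induction on $k$, that $\{x\in\mathbf Z_p^k:|f(x)|_p<\varepsilon\}$ has measure $O(\varepsilon^c)$ for some $c>0$. We may assume that $f$ has degree $D\geqslant1$ in $X_k$, with leading coefficient $f_0$. The set where $|f_0|_p<\varepsilon^{1/2}$ is handled by induction. Outside it, $|f|_p<\varepsilon$ forces $x_k$ to lie within $\varepsilon^{1/(2D)}$ of one of $D$ roots in $\overline{\mathbf Q}_p$. This proves the claim.

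The condition in the lemma depends only on $x$ modulo the least power $p^u>T$. Each residue class contains a proportion $O(p^{-uk})$ of the box, and multiplication by the $u_i$ permutes the classes. ∎

**Lemma 2.2.** *Let $\phi=F/G$ with $F,G\in\mathbf Z[X_1,\dots,X_N]$. There are integer polynomials $R_k(X;Y)$, homogeneous of degree $k$ in $Y$, such that*
$$\phi(x+y)=\sum_{k\geqslant0}\frac{R_k(x;y)}{G(x)^{k+1}}$$
*whenever $x,y\in\mathbf Z_p^N$ and $|y|_p<|G(x)|_p$. If $|G(x)|_p\geqslant1/T$, the term of index $k$ has absolute value at most $T^{k+1}|y|_p^k$.*

*Proof.* Expand $1/G(x+y)$ as a geometric series in $(G(x+y)-G(x))/G(x)$. Multiply by $F(x+y)$ and collect the terms of each degree in $y$. ∎

## 3. First step

In this section we find a rational function on $Z$ whose values at many points of a variable curve are algebraically independent.

### 3.1. Restriction to a general curve

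**Lemma 3.1.** *For a general $\gamma\in S_r$ one has*
$$h^0(\mathbf P^1,\gamma^*\mathcal K)\leqslant r\deg\mathcal F+n(n+1).$$

*Proof.* We use the argument of Grauert and Mülich [OSS, Ch. II, §2].

Let $V^\circ$ be the open set on which $T_V/\mathcal K$ is locally free. Its complement has codimension at least $2$. Let $S^\circ\subset S_r$ be the dense open set of tuples that define a morphism to $V^\circ$ and for which $\gamma^*\mathcal K$ has the generic splitting type. It is stable under $\mathrm{SL}_2$.

Some integer $k\in\{1,\dots,n+1\}$ does not occur in this splitting type. On $S^\circ\times\mathbf P^1$, the summands of degree $>k$ form a subbundle $\mathcal E'$ of the pull-back of $\mathcal K$. The quotient $\mathcal E''$ has degrees $<k$ on each curve.

The subbundle $\mathcal E'$ defines a map to a Grassmann bundle of $\mathcal K$. The derivative of this map along the fibres of $\mathrm{ev}$ is a homomorphism
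$$T_{\mathrm{ev}}\otimes\mathcal E'\longrightarrow\mathcal E''. \tag{2}$$
On $\{\gamma\}\times\mathbf P^1$, the bundle $T_{\mathrm{ev}}$ is the kernel of the composite
$$S_r\otimes\mathcal O\to\bigoplus_i\mathcal O(r\beta_i)\to\gamma^*T_V.$$
The kernel of the first arrow is a sum of copies of $\mathcal O(-1)$. The kernel of the second is trivial, by (1). So all summands of $T_{\mathrm{ev}}\otimes\mathcal E'$ have degree at least $k$, and (2) vanishes.

The fibres of $\mathrm{ev}$ are irreducible. Hence the fibre of $\mathcal E'$ at $(\gamma,t)$ depends only on $(\gamma(t),t)$. By $\mathrm{SL}_2$-equivariance it depends only on $\gamma(t)$. Thus $\mathcal E'$ is generically the pull-back of a saturated subsheaf $\mathcal G\subset\mathcal K$.

A general $\gamma$ avoids the locus where $\mathcal K/\mathcal G$ is not locally free. For such $\gamma$, the subbundles $\gamma^*\mathcal G$ and $\mathcal E'|_\gamma$ coincide. So the summands of degree $>k$ have total degree $r\deg\mathcal G\leqslant r\deg\mathcal F$. Each of them contributes its degree plus one to $h^0$, and each other summand contributes at most $k\leqslant n+1$. ∎

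### 3.2. Reduction to a single function

Let $\phi=F/G$ be as in Lemma 2.2, and let $e,\rho\geqslant1$. For $g=(g_0,\dots,g_e)\in(\mathbf A^N)^{e+1}$ write $g(t)=\sum_k g_kt^k$. Consider the map
$$g\longmapsto\big(\phi(g(t_1)),\dots,\phi(g(t_\rho))\big). \tag{3}$$
Multiply the $i$-th row of its Jacobian matrix by $G(g(t_i))^2$. The resulting matrix has entries in $\mathbf Z[g,t_1,\dots,t_\rho]$.

**Definition 3.2.** We say that $\phi$ *has rank at least $\rho$ in degree $e$* if this matrix has a $\rho\times\rho$ submatrix $\mathcal J$ whose determinant $J(g,\mathbf t)$ is not the zero polynomial.

We regard rational functions on $Z$ as rational functions on $\mathbf A^N$, by way of $\pi$ and the universal torsor.

**Proposition 3.3.** *If $r\delta>n^2$, there is a $\phi\in\mathbf Q(Z)$ of rank at least $r\delta-n^2$ in degree $r\beta_+$.*

*Proof.* Let $\Phi=(\phi_1,\dots,\phi_m)$ be a set of generators of $\mathbf Q(Z)$, and take a general $\gamma\in S_r(\mathbf Q)$. The curve $c(t)=\Phi(\gamma(t))$ is not constant, since $\gamma(0)$ and $\gamma(1)$ can be prescribed independently. Consider the linear map
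$$S_r(\mathbf Q)\to\mathbf Q(t)^m,\qquad \xi\longmapsto d\Phi_{\gamma(t)}(\xi(t)).$$
Its kernel consists of those $\xi$ whose image in $H^0(\gamma^*T_V)$ lies in $H^0(\gamma^*\mathcal K)$. By (1) and Lemma 3.1, its image $\Xi$ has dimension at least
$$(r|\beta|+N)-(N-n)-r\deg\mathcal F-n(n+1)=r\delta-n^2=:\rho .$$

A non-zero element of $\Xi$ vanishes at only finitely many $t$. We can therefore choose, one after another, numbers $t_1,\dots,t_\rho\in\mathbf Q$ and linear forms $\lambda_1,\dots,\lambda_\rho$ on $\mathbf Q^m$ such that:

- $\Phi$ is regular at each $\gamma(t_i)$, and the points $c(t_i)$ are distinct;
- the forms $\zeta\mapsto\lambda_i(\zeta(t_i))$ are linearly independent on $\Xi$.

By interpolation there is a $\psi\in\mathbf Q[Y_1,\dots,Y_m]$ whose differential at $c(t_i)$ is $\lambda_i$ for all $i$. For $\phi=\psi\circ\Phi$, the differential of (3) at $\gamma$ has rank $\rho$. ∎

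## 4. Second step

We now turn this algebraic independence into a lower bound for the number of values. The bound does not involve the degree of $\phi$.

Let $\phi=F/G$ have rank at least $\rho$ in degree $e$. Fix $b\geqslant1$ and distinct primes $p_1,\dots,p_b$. Implied constants may depend on these data.

Let $P$ tend to infinity along a sequence. For each $P$, let $A$ be a set of integer points in a cube $x^*+[0,P]^N$, where $x^*\in\mathbf Z^N$ is arbitrary. We assume that $G$ does not vanish on $A$ and that
$$\#A\geqslant P^{N-o(1)} .$$

### 4.1. Preparation of the set

Choose an integer $T=T(P)$ with $T=P^{o(1)}$, growing fast enough that $\log P=T^{o(1)}$ and $\#A\geqslant P^NT^{-o(1)}$. By Lemma 2.1, after discarding $o(\#A)$ points we may assume that
$$|G(x)|_{p_i}\geqslant 1/T\qquad(x\in A,\ 1\leqslant i\leqslant b). \tag{4}$$

Put $q=P^{1/2}T^{-e}$. Let $q_i$ be the largest power of $p_i^{\,b!}$ not exceeding $q$, so that $q_i\asymp q$. For $x\in A$ set
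$$w_i(x)=\phi(x)\bmod q_i\mathbf Z_{p_i}\ \in\ \mathbf Q_{p_i}/q_i\mathbf Z_{p_i}.$$

**Lemma 4.1.** *There are a subset $A_0\subset A$ with $\#A_0\geqslant P^NT^{-o(1)}$ and positive numbers $L_1,\dots,L_b$ such that:*

1. *on any subset of $A_0$ where $w_1,\dots,w_{j-1}$ are constant, $w_j$ takes at most $L_j$ values;*
2. $\#\phi(A)\geqslant L_1\cdots L_b\,P^{-o(1)}$.

*Proof.* For $x\in A$ and $0\leqslant j\leqslant b$, let $m_j(x)$ be the number of $x'\in A$ with $w_i(x')=w_i(x)$ for all $i\leqslant j$. By the pigeonhole principle there are integers $k_0,\dots,k_b$ and a set $A_0$ with $\#A_0\gg\#A/(\log P)^b$ on which
$$2^{k_j}\leqslant m_j(x)<2^{k_j+1}\qquad(0\leqslant j\leqslant b).$$
The first assertion holds with $L_j=2^{k_{j-1}+1-k_j}$.

We have $L_1\cdots L_b\leqslant2^{\,b-k_b}\#A$. On the other hand, $(w_1,\dots,w_b)$ takes at least $2^{-k_b-1}\#A_0$ values on $A_0$. This gives the second assertion. ∎

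### 4.2. Curves with many points in $A_0$

Fix $j$ with $0\leqslant j<b$. Our aim is to bound $L_{j+1}$ from below. Put
$$M=(q_1\cdots q_j)^{1/j},$$
with $M=1$ if $j=0$. This is an integer. It is at most $q$, and it is prime to $p_{j+1}$.

Let $\Omega$ be the set of curves
$$g(t)=x_0+M(h_1t+\dots+h_et^e),$$
where $x_0$ runs over the integer points of $x^*+[-eP,P]^N$ and each $h_k$ over the integer points of $[1,P^{1/2}]^N$.

**Lemma 4.2.** *There are integers $t_1,\dots,t_\rho$ and a subset $\Omega'\subset\Omega$ with $\#\Omega'\geqslant T^{-o(1)}\#\Omega$ such that every $g\in\Omega'$ satisfies*
$$g(t_1),\dots,g(t_\rho)\in A_0,\qquad |J(g,\mathbf t)|_{p_{j+1}}\geqslant1/T .$$

*Proof.* For $1\leqslant t\leqslant T$, the vector $g(t)-x_0$ lies in $[0,eP]^N$. So for fixed $t$ and $h_1,\dots,h_e$, exactly $\#A_0$ choices of $x_0$ give $g(t)\in A_0$.

Let $f(g)$ be the proportion of $t\in\{1,\dots,T\}$ with $g(t)\in A_0$. The mean of $f$ over $\Omega$ is at least $T^{-o(1)}$. By Hölder's inequality, so is the mean of $f^\rho$. The latter is the proportion of pairs $(g,\mathbf t)\in\Omega\times\{1,\dots,T\}^\rho$ that satisfy the first condition.

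By Lemma 2.1, the second condition fails for a proportion $O(T^{-c})$ of the pairs. Discard these pairs and choose $\mathbf t$ by the pigeonhole principle. ∎

For $g\in\Omega'$ we write
$$W_i(g)=\big(w_i(g(t_1)),\dots,w_i(g(t_\rho))\big).$$

### 4.3. Values at the new prime

**Lemma 4.3.** *The map $W_{j+1}$ takes at least $q^{\rho}T^{-O(1)}$ values on $\Omega'$.*

*Proof.* Write $p=p_{j+1}$. The columns of $\mathcal J$ correspond to $\rho$ of the scalar coefficients of $g$. Fix all the other coefficients.

Let $g,g'\in\Omega'$ differ in those $\rho$ coefficients by a non-zero vector $v$ with $|v|_p<T^{-4}$. By (4) and Lemma 2.2,
$$\phi(g'(t_i))-\phi(g(t_i))=\frac{(\mathcal Jv)_i}{G(g(t_i))^2}+\epsilon_i,\qquad |\epsilon_i|_p\leqslant T^3|v|_p^2<\frac{|v|_p}{T}.$$
The matrix $\mathcal J$ is integral, so Cramer's rule gives
$$|\mathcal Jv|_p\geqslant|J|_p|v|_p\geqslant|v|_p/T.$$
Since $|G(g(t_i))|_p\leqslant1$, one of the above differences has absolute value at least $|v|_p/T$. Hence $W_{j+1}(g)=W_{j+1}(g')$ forces $|v|_p\leqslant T/q_{j+1}$.

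Now cover $\mathbf Z_p^\rho$ by $T^{O(1)}$ balls of radius less than $T^{-4}$. We see that prescribing $W_{j+1}$ confines the $\rho$ coefficients to $T^{O(1)}$ residue classes modulo $q_{j+1}$.

Each coefficient runs through an arithmetic progression with at least $q_{j+1}$ terms and difference prime to $p$. So every fibre of $W_{j+1}$ has at most $T^{O(1)}q^{-\rho}\#\Omega$ elements. The lemma follows from the lower bound for $\#\Omega'$. ∎

### 4.4. Values at the old primes

**Lemma 4.4.** *The map $(W_1,\dots,W_j)$ takes at most $q^{\,j+e\binom j2}T^{O(1)}$ values on $\Omega'$.*

*Proof.* We may assume $j\geqslant1$. Fix $i\leqslant j$ and write $p=p_i$. Then $|M|_p=q_i^{-1/j}$, which is less than $1/T$ for large $P$. Since $x_0\equiv g(t_1)\pmod M$, (4) gives $|G(x_0)|_p\geqslant1/T$.

Write $y(t)=h_1t+\dots+h_et^e$. For every integer $t$, Lemma 2.2 gives
$$\phi(g(t))=\sum_{k\geqslant0}M^k\,\frac{R_k(x_0;y(t))}{G(x_0)^{k+1}} .$$

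The sum of the terms with $k\geqslant j$ has absolute value at most $T^{j+1}/q_i$. So its values at $t_1,\dots,t_\rho$ admit only $T^{O(1)}$ possibilities modulo $q_i\mathbf Z_p$.

The terms with $k<j$ form a polynomial in $t$ of degree at most $e(j-1)$. Only terms with $k\geqslant\lceil l/e\rceil$ contribute to its coefficient of $t^l$. That coefficient therefore has absolute value at most $T^jq_i^{-\lceil l/e\rceil/j}$, and admits at most $T^jq_i^{1-\lceil l/e\rceil/j}$ possibilities modulo $q_i\mathbf Z_p$. Now
$$\sum_{l=0}^{e(j-1)}\Big(1-\frac{\lceil l/e\rceil}{j}\Big)=1+\frac{e(j-1)}2 .$$
Hence $W_i$ takes at most $q^{1+e(j-1)/2}T^{O(1)}$ values. It remains to multiply over $i\leqslant j$. ∎

**Proposition 4.5.** *Under the hypotheses of this section, $\#\phi(A)\geqslant P^{\sigma-o(1)}$, where*
$$\sigma=\frac12\left(b-\frac{\binom b2+e\binom b3}{\rho}\right).$$

*Proof.* By the first part of Lemma 4.1, once $(W_1,\dots,W_j)$ is known, $W_{j+1}$ has at most $L_{j+1}^\rho$ possible values. Lemmas 4.3 and 4.4 therefore give
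$$q^\rho\leqslant L_{j+1}^{\rho}\,q^{\,j+e\binom j2}\,T^{O(1)} .$$
Take $\rho$-th roots and multiply over $0\leqslant j<b$. Since $q=P^{1/2-o(1)}$ and $T=P^{o(1)}$, the second part of Lemma 4.1 gives the result. ∎

## 5. Conclusion and interpretation of the exponent

We first combine the two steps.

**Proposition 5.1.** *Put $s_0=\frac{\beta_-}{3}\sqrt{2\delta/\beta_+}$. There is an $\eta>0$ such that, for all large $B$, every subset $\mathcal A\subset\mathcal B(B)$ with $\#\mathcal A\geqslant B^{|\beta|-\eta}$ satisfies $\#\pi(\mathcal A)\geqslant B^{s_0+\eta}$.*

*Proof.* Let $y=\sqrt{2\delta/\beta_+}$, $u=\lfloor y\rfloor$ and $b=u+1$. Take $e=r\beta_+$ and $\rho=r\delta-n^2$. As $r\to\infty$, the exponent $\sigma$ of Proposition 4.5 tends to
$$\frac12\Big(1+u-\frac{u^3-u}{3y^2}\Big)\geqslant\frac12+\frac u3\geqslant\frac y3+\frac16 .$$
Fix $r$ so large that $\sigma\geqslant y/3+1/7$, and let $\phi=F/G$ be given by Proposition 3.3.

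Suppose that the proposition is false. Then along some sequence $B\to\infty$ there are sets $\mathcal A$ with
$$\#\mathcal A\geqslant B^{|\beta|-o(1)},\qquad \#\pi(\mathcal A)\leqslant B^{s_0+o(1)}.$$
Lift these points to $\mathbf Z^N$. After discarding the $O(B^{|\beta|-\beta_-})$ lifts on a fixed hypersurface, we may assume that $G(x)\neq0$ and that $\phi(x)$ is determined by the image of $x$ in $Z$.

Cover the box $|x_i|\leqslant B^{\beta_i}$ by $O(B^{|\beta|}P^{-N})$ cubes of side $P=B^{\beta_-}$. One of them contains $P^{N-o(1)}$ lifts. Proposition 4.5 then gives
$$\#\pi(\mathcal A)\geqslant P^{\sigma-o(1)}\geqslant B^{s_0+\beta_-/7-o(1)},$$
a contradiction. ∎

### 5.1. The invariant $\delta$ and the Batyrev–Manin exponent

Let $L$ be an ample divisor on $V$. For an irreducible subvariety $Y$ with desingularization $\widetilde Y$, put
$$a(Y,L)=\inf\{t\geqslant0:K_{\widetilde Y}+tL\text{ is pseudo-effective}\}.$$
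We set $a(Y,L)=0$ when $Y$ is a point.

Let $X$ be the closure of a component of the geometric generic fibre of $\pi$. The components are conjugate, so $a(X,L)$ does not depend on the choice. It is also the invariant of the components of a very general complex fibre.

We use two known results on foliations.

**Theorem 5.2** (Campana–Păun). *Let $\mathcal G\subset T_V$ be a non-zero saturated subsheaf closed under the Lie bracket.*

1. *If all Harder–Narasimhan slopes of $\mathcal G$ with respect to some movable class are positive, then the leaves of $\mathcal G$ are algebraic, and the closure of a general leaf is rationally connected.*
2. *Suppose that the leaves are algebraic, and let $Y$ be the closure of a very general leaf. If $t>0$ is rational and $K_{\widetilde Y}+tL$ is big, then $tL-c_1(\mathcal G)$ is pseudo-effective.*

The first statement is [CP, Theorem 1.1]. The second is the positivity of the relative log canonical divisor minus the ramification divisor; see [CP, §3] or [Dr, §4]. One applies it on a model of the family of leaves, taking as boundary a general effective $\mathbf Q$-divisor equivalent to $tL$ with small coefficients, and pushes forward to $V$.

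**Lemma 5.3.** *One has $\deg\mathcal F\leqslant a(X,L)\,L\cdot\beta$. If $\mathcal F\neq0$, it is the tangent sheaf of a rational fibration whose very general fibre $Y$ is rationally connected, is contracted by $\pi$, and satisfies $\deg\mathcal F\leqslant a(Y,L)\,L\cdot\beta$.*

*Proof.* We may assume that $\mathcal F\neq0$. Since $\mathcal K$ is closed under the bracket, the bracket induces a linear map $\bigwedge^2\mathcal F\to\mathcal K/\mathcal F$. Modulo torsion, the slopes of the source are positive, by the tensor product theorem of [GKP]. The slopes of the target are at most $0$. So this map vanishes, and the first part of Theorem 5.2 applies to $\mathcal F$.

For every rational $t>a(Y,L)$, the second part shows that $tL-c_1(\mathcal F)$ is pseudo-effective. As $\beta$ is movable, we obtain $\deg\mathcal F\leqslant a(Y,L)\,L\cdot\beta$.

Finally, $\mathcal F\subset\mathcal K$, so each component of a very general fibre of $\pi$ is itself fibred by leaves of $\mathcal F$. On a smooth model of such a component, the canonical divisor restricts to that of a general leaf, and a big divisor restricts to a big divisor. Hence $a(Y,L)\leqslant a(X,L)$. ∎

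### 5.2. Conclusion

The conjecture of Batyrev and Manin predicts that a dense open subset of a general fibre contains $O(B^{|\beta|-\Delta+\varepsilon})$ points of $\mathcal B(B)$, where
$$\Delta=-K_V\cdot\beta-a(X,L)\,L\cdot\beta .$$
Lemma 5.3 says that $\delta\geqslant\Delta$. We arrive at the main result.

**Theorem 5.4.** *Let $V$ be a smooth projective split toric variety over $\mathbf Q$, and let $\pi:V\dashrightarrow Z$ be any dominant rational map over $\mathbf Q$ with $\dim Z\geqslant1$. Let $L$ be ample and let $\beta$ be as in §2.1. Suppose that $\Delta>0$, and put*
$$s=\frac{\beta_-}{3}\sqrt{\frac{2\Delta}{\beta_+}} .$$
*There is an $\eta>0$ such that all but $O(B^{|\beta|-\eta})$ points of $\mathcal B(B)$ lie on a fibre of $\pi$ containing at most $B^{|\beta|-s}$ points of $\mathcal B(B)$.*

*In particular, for $V=\mathbf P^n$ with its usual height, one has $\Delta=n+1-a(X,H)$ and $s=\frac13\sqrt{2\Delta}$.*

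*Proof.* Let $\mathcal A$ be the set of points lying on fibres that contain more than $B^{|\beta|-s}$ points. There are $O(B^s)$ such fibres, and $s\leqslant s_0$. Proposition 5.1 therefore gives $\#\mathcal A<B^{|\beta|-\eta}$ for large $B$. ∎

**Corollary 5.5.** *Let $n,d\geqslant2$. Let $F,G\in\mathbf Z[x_0,\dots,x_n]$ be non-proportional forms of degree $d$, with $F$ non-singular. Put $s=\frac13\sqrt{2\min(d,n+1)}$.*

*Then, for some $\eta>0$, all but $O(B^{n+1-\eta})$ points of height at most $B$ lie on a member of the pencil $uF+vG=0$ that has at most $B^{n+1-s}$ points in $\mathcal B(B)$. Moreover, $F$ takes $\gg B^{s-1}$ distinct values on $\mathbf Z^{n+1}\cap[-B,B]^{n+1}$.*

*Proof.* The general member is smooth, so $a(X,H)=\max(n+1-d,0)$ by adjunction. This gives the first assertion. For the second, apply Proposition 5.1 to $\pi=F/x_0^d$, and note that $\pi(x)$ is determined by $F(x)$ and $x_0$. ∎

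**Corollary 5.6.** *Let $\pi:\mathbf P^n\dashrightarrow Z$ be as above, and let $s>0$ satisfy $\frac92s^2<n+1$. Suppose that, along a sequence $B\to\infty$, some set of $B^{n+1-o(1)}$ points of height at most $B$ has at most $B^{s+o(1)}$ images under $\pi$.*

*Then the general fibre of $\pi$ is swept out by rationally connected subvarieties $Y$ with*
$$a(Y,H)\geqslant n+1-\tfrac92s^2,\qquad \operatorname{codim}_{\mathbf P^n}Y\leqslant\tfrac92s^2 .$$

*Proof.* Proposition 5.1 gives $\delta\leqslant\frac92s^2$. Hence $\deg\mathcal F\geqslant n+1-\frac92s^2>0$, and Lemma 5.3 gives the first inequality. The second follows from the standard bound $a(Y,H)\leqslant\dim Y+1$. ∎

## References

[BM] V. V. Batyrev, Yu. I. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. 286 (1990).

[Bi] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. London Ser. A 265 (1962).

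[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

[Co] D. A. Cox, *The functor of a smooth toric variety*, Tôhoku Math. J. 47 (1995).

[DW] Y. Diao, L. Wurzinger, *Forms and polynomial covers in many variables*, arXiv:2611.33114.

[Dr] S. Druel, *On foliations with nef anti-canonical bundle*, Trans. Amer. Math. Soc. 369 (2017).

[GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016).

[HL] M. Hase-Liu, *Birch's theorem over function fields with quadratically many variables*, arXiv:2608.27285.

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[LRT] B. Lehmann, E. Riedl, S. Tanimoto, *Non-free sections of Fano fibrations*, arXiv preprint (2023).

[Ma] O. Marmon, *The density of integral points on hypersurfaces of degree at least four*, Acta Arith. 141 (2010).

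[M1] T. Mignot, *Points de hauteur bornée sur les hypersurfaces lisses des variétés toriques*, arXiv preprint (2014).

[M2] T. Mignot, *Points de hauteur bornée sur les hypersurfaces lisses des variétés toriques. Cas général*, arXiv:1802.02832.

[OSS] C. Okonek, M. Schneider, H. Spindler, *Vector bundles on complex projective spaces*, Birkhäuser (1980).

[Pe] E. Peyre, *Beyond heights: slopes and distribution of rational points*, in Arakelov Geometry and Diophantine Applications, Lecture Notes in Math. 2276 (2021).

[PS] M. Pieropan, D. Schindler, *Points of bounded height on certain subvarieties of toric varieties*, arXiv:2403.19397.

[Sa1] P. Salberger, *Tamagawa measures on universal torsors and points of bounded height on Fano varieties*, Astérisque 251 (1998).

[Sa2] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. 126 (2023).

[TZS] A. Ta-Shma, D. Zuckerman, S. Safra, *Extractors from Reed–Muller codes*, J. Comput. System Sci. 72 (2006).
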